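\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{nota}[theorem]{Notation}
\numberwithin{equation}{theorem}

\newcommand{\V}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\disc}{\operatorname{disc}}

\title{On the canonical map of varieties of large geometric genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a variety of large geometric genus, fibered over a curve in varieties of general type of bounded dimension and volume. We show that $|K_X|$ cuts the complete canonical system on a general fiber, unless the transcendental cohomology of the fibers splits over $\mathbf Q$ with a summand of bounded complexity. As a consequence we obtain a structure theorem for all surfaces of large geometric genus whose canonical map has degree at least $5$, with no hypothesis on Galois groups or base loci. Such a surface is fibered in curves which either have a special automorphism or move while keeping fixed a large abelian subvariety of their Jacobian. The proofs rest on a uniform positivity theorem for the Hodge bundles of integral variations of Hodge structure of arbitrary weight.
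\end{abstract}

\maketitle

\section*{Introduction}

Beauville \cite{Bea79} and Xiao \cite{Xia86} proved that the canonical map of a surface of large geometric genus, if generically finite, has degree at most $8$. The structure of the surfaces that occur has been described under additional hypotheses. Gallego and Purnaprajna classified the quadruple Galois canonical covers of surfaces of minimal degree and found their bicanonical maps (see \cite{GP10}). Doroth\'ee and Gallego \cite{DG26} classified the abelian canonical covers of degrees $5$ to $8$ of smooth surfaces of minimal degree. Mendes Lopes, Pardini and Pignatelli \cite{MPP26} bounded $p_g$ for odd degree at least $7$, assuming that the general canonical curve is smooth.

\medskip

Unbounded families of examples have two main sources (see \cite{MP21}). One is the action of a finite group. The other is the method of generating pairs, due to Beauville and developed by Ciliberto, Pardini and Tovena \cite{CPT00}, in which a curve moves on a fixed irregular surface. Our first result says that in degree at least $5$ one of these two phenomena, an automorphism or a fixed part of a Jacobian, is always present.

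\begin{theorem}\label{main.surfaces}
There is a constant $C$ with the following property. Let $S$ be a minimal surface of general type with $p_g(S)>C$, whose canonical map $\varphi$ is generically finite of degree $d\geq 5$. Then $S$ has a fibration, with base and fibers of genus at most $C$, whose general fiber $F$ is mapped by $\varphi$ with degree $d$ onto a rational curve. The Jacobian of $F$ contains an abelian subvariety $A\neq JF$, of degree at most $C$, such that
\[
\dim A\geq \Bigl(1-\frac 2d\Bigr)(g(F)-1)
\]
and such that all $1$--forms pulled back from $JF/A$ are cut on $F$ by $H^0(K_S)$. Moreover, at least one of the following holds:
\begin{enumerate}
\item[1)] $F$ has an involution and $\varphi|_F$ is given by the anti--invariant forms;
\item[2)] $d=6$, $F$ is an \'etale cyclic triple cover of a curve of genus $2$, and $\varphi|_F$ is given by the forms of trace zero;
\item[3)] $F$ belongs to a non--isotrivial algebraic family of smooth curves whose Jacobians all contain $A$.
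\end{enumerate}
If $d$ is odd, only 3) is possible.
\end{theorem}

The splitting of the Jacobian is an instance of a fact that holds in every dimension. For a fibration $f:X\to B$ over a curve, with $n$--dimensional fibers, let $\TT$ be the smallest subvariation of Hodge structure of $R^nf_*\mathbf Q$ containing the classes of type $(n,0)$. A splitting of $\TT$ induces a splitting of $f_*\omega_X$, hence of $H^0(K_X)$.

\begin{theorem}\label{main.fibered}
Given $n$ and $v$ there is a constant $C$ with the following property. Let $f:X\to B$ be a fibration over a curve, whose general fiber $F$ is of general type, of dimension $n$ and of volume at most $v$. Then either
\begin{enumerate}
\item[1)] the restriction $H^0(K_X)\to H^0(K_F)$ is surjective; or
\item[2)] $g(B)<2p_g(F)$ and $\TT=\TT'\oplus\TT''$, where $\TT'\neq0$ has nontrivial local monodromy at no more than $C$ points and contributes at most $C$ to $p_g(X)$, and every $n$--form on $F$ belonging to $\TT''$ is cut by $H^0(K_X)$.
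\end{enumerate}
In particular, 1) holds whenever $\TT$ is irreducible over $\mathbf Q$ and $p_g(X)>C$.
\end{theorem}

Both theorems follow from a result in Hodge theory, Theorem~\ref{height}. It says that, for variations whose fibers range in a bounded family, a quotient $U$ of the top Hodge bundle is carried by a \emph{rational} subvariation whose top Hodge bundle has degree at most $C(g(B)+\deg U)$. The closest earlier result we know is the decomposition of $f_*\omega_{X/B}$ into an ample and a unitary flat summand, due to Fujita and to Catanese and Dettweiler \cite{CD17}. That decomposition describes the quotients of degree zero, whereas the canonical map depends on quotients of small positive degree. For direct images of pluricanonical bundles, lower bounds on the slopes were given by Codogni, Patakfalvi and Tasin \cite{CPT25}.

\medskip

Section 1 collects the Hodge theory we need. Section 2 contains the main step. We attach to a line in the dual of the Hodge bundle a nef class and a foliation, and show that the class of the foliation has intersection zero with the boundary unless the line lies in a proper subvariation. The use of a real analytic map whose fibers are the null leaves of a curvature form, followed by a bigness criterion and Noetherian induction, is modeled on the use of the Betti map by Cantat, Gao, Habegger and Xie \cite{CGHX21} and by Dimitrov, Gao and Habegger \cite{DGH21}. In Section 3 we combine this with the Arakelov inequality to prove Theorem~\ref{height}.

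\medskip

Section 4 deals with fibered varieties and Section 5 with surfaces. There we also treat degrees $3$ and $4$ when the canonical image is covered by curves of bounded degree; this includes the canonical covers of scrolls, Galois or not. Our constants are not effective, and we do not decide whether case 3) of Theorem~\ref{main.surfaces} occurs for odd $d$.

\section{Preliminaries and notation}

\noindent{\bf Convention.} The ground field is $\mathbf C$. A fibration is a surjective morphism with connected fibers from a smooth projective variety onto a smooth projective curve.

\begin{nota}
We will use the following terminology.
\begin{enumerate}
\item A \emph{Hodge structure} is a Hodge structure of weight $n\geq1$ on a lattice $H$, with $H_{\mathbf C}=\bigoplus_{p=0}^nH^{p,n-p}$, together with an integral polarization $Q$. Isomorphisms preserve $Q$. We write $\langle x,y\rangle$ for the Hermitian multiple of $Q(x,\bar y)$ such that $(-1)^p\langle\ ,\ \rangle$ is the Hodge metric on $H^{p,n-p}$, and $\|\ \|$ for the Hodge norm. A substructure $R$ is always saturated, and $\disc R=|\det Q|_R|$. A \emph{variation} is a variation of such structures.

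\item $B$ is a smooth projective curve of genus $b$. A \emph{variation $\V$ on $B$} is a variation on a dense Zariski open subset, and $s(\V)$ is the number of points of $B$ with nontrivial local monodromy.

\item If $\mathcal V$ is Deligne's extension of $\V\otimes\mathcal O$, with eigenvalues of the residues in $[0,1)$, and $\mathcal F^\bullet$ is the extended Hodge filtration, we set
\[
\LL(\V)=\mathcal V/\mathcal F^1,\qquad \E(\V)=\LL(\V)^*,\qquad \Lambda(\V)=\bigotimes_{p\geq1}\det\mathcal F^p .
\]
We use the same notation on the complement of a simple normal crossings divisor when the local monodromies are unipotent. If $\V'$ is a subvariation with orthogonal complement $\V''$, then $\E(\V)=\E(\V')\oplus\E(\V'')$.

\item A set $\mathcal S$ of Hodge structures is \emph{bounded} if its members are isomorphic to fibers of finitely many variations over smooth quasi--projective varieties. A variation on $B$ \emph{has fibers in $\mathcal S$} if this is so, up to isomorphism, over a dense Zariski open subset.
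\end{enumerate}
\end{nota}

We gather in one statement the known results that we will use.

\begin{theorem}\label{known}
Let $Y$ be a smooth connected projective variety, let $\Delta$ be a simple normal crossings divisor, and let $\HH$ be a variation on $Y^\circ=Y\setminus\Delta$ with monodromy group $\Gamma$.
\begin{enumerate}
\item[1)] {\rm (\cite{Gri70}, \cite{Sch73}, \cite{CKS86})} The local monodromies are quasi--unipotent, hence unipotent if $\Gamma$ is trivial modulo $3$. Assume they are unipotent. Then the $\mathcal F^p$ are subbundles of Deligne's extension and their formation commutes with pullback. The variation extends across the components of $\Delta$ with trivial monodromy. Near $\Delta$, the ratio between the Hodge metric and a smooth metric is bounded above and below by powers of $-\log|s_\Delta|$, where $s_\Delta$ is an equation of $\Delta$.

\item[2)] {\rm (\cite{Gri70}, \cite{FFS14})} In the unipotent case $\E(\HH)$ and $\Lambda(\HH)$ are nef. The curvature of $\Lambda(\HH)$ is semipositive, and its kernel is that of the differential of the period map. Period maps from a disc do not increase distances, for suitably normalized invariant metrics.

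\item[3)] {\rm (\cite{Del71}, \cite{Sch73}, \cite{And92})} The Lie algebra $\mathfrak g$ of the Zariski closure of $\Gamma$ is semisimple, and it is a sub--Hodge structure of $\operatorname{End}H_{\mathbf Q}$ at every point. A rational subspace that is stable under a subgroup of finite index of $\Gamma$ and is a sub--Hodge structure at one point of the universal cover is so at every point.

\item[4)] {\rm (\cite{CDK95})} If $\HH_1,\HH_2$ are variations on $Y^\circ$ of the same weight, the integral Hodge classes in $\operatorname{Hom}(\HH_1,\HH_2)$ of norm at most a given constant form an algebraic subvariety of the associated vector bundle, finite over $Y^\circ$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{arakelov}
Let $\V$ be a variation on $B$ of rank $r$ and weight $n$. Let $\pi:B'\to B$ be a Galois cover of degree $e$ such that $\pi^*\V$ has unipotent local monodromies.
\begin{enumerate}
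\item[1)] There is an equivariant injection $\pi^*\LL(\V)\to\LL(\pi^*\V)$, and $\E(\V)$ is nef.
\item[2)] There is a constant $c_0=c_0(r,n)$ such that
\[
\deg\Lambda(\pi^*\V)\leq c_0\,e\,(b+s(\V))\quad\text{and}\quad \deg\E(\V)\leq c_0(b+s(\V)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Deligne's extension of $\V$, with its filtration, is the invariant part of the direct image of that of $\pi^*\V$. This gives the injection, whose cokernel has length at most $e\,r\,s(\V)$. Dually, $\pi^*\E(\V)$ contains a nef bundle of the same rank, so it is nef.

The numbers $e^{-1}\deg\mathcal F^p(\pi^*\V)$ do not depend on $\pi$. We compute them on the cover that trivializes $\V$ modulo $3$, which is \'etale outside $s(\V)$ points. Removing the preimages of these points leaves an open curve of Euler characteristic $\chi=e(2-2b-s(\V))$. The Arakelov inequality \cite{JZ02} bounds $\deg\mathcal F^p$ by $\max(0,-\chi)$ times a constant depending only on $r$ and $n$. This yields 2).
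\end{proof}

\section{Special points of a line in the dual of the Hodge bundle}

In this section $Y$, $\Delta$ and $\HH$ are as in Theorem~\ref{known}, the local monodromies are unipotent, and $m=\dim Y\geq1$. We fix a line subbundle $T\subset\LL(\HH)$ and set $P=T^*$, which is nef.

We say that $T$ is \emph{degenerate} if $T\subset\LL(\HH')$ for some subvariation $\HH'\neq\HH$. We denote by $Z\subset Y^\circ$ the set of points $y$ at which the Hodge structure has an automorphism $\sigma\neq1$ acting as the identity on $T_y$. It is Zariski closed by Theorem~\ref{known}, 4). When the base is a curve, we extend the variation across the points with trivial monodromy, and we call a point \emph{special} if it has nontrivial monodromy or lies in $Z$. Our goal is the following estimate.

\begin{theorem}\label{special}
Assume that $T$ is not degenerate. Let $G$ be a big line bundle on $Y$ and let $\varepsilon>0$. There are a constant $C$ and a Zariski closed subset $Y'\subsetneq Y$, containing $\Delta$, such that for every curve $B$ and every morphism $\psi:B\to Y$ with $\psi(B)\not\subset Y'$, the number of special points of $(\psi^*\HH,\psi^*T)$ is at most
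\[
\varepsilon\deg\psi^*G+C\deg\psi^*P .
\]
\end{theorem}

The proof requires three lemmas. Let $\widetilde Y$ be the universal cover of $Y^\circ$, over which $\HH$ is a constant lattice $H$. Since $H^{0,n}$ maps isomorphically onto $\LL(\HH)$, a local holomorphic generator of $T$ lifts to a real analytic section $v$ of $H^{0,n}$. We obtain a $\Gamma$--equivariant real analytic map
\[
\beta:\widetilde Y\longrightarrow\mathbf P(H_{\mathbf C}),\qquad y\longmapsto \mathbf C\,v(y).
\]
The curvature form of $P$ is $\Theta=dd^c\log\|v\|^2$, where $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

\begin{lemma}\label{betti}
The form $\Theta$ is semipositive and $\ker\Theta=\ker d\beta$.
\end{lemma}

\begin{proof}
We restrict to a disc with coordinate $z$. The bundle $H^{0,n}=\overline{\mathcal F^n}$ is antiholomorphic, so $v_z\in H^{0,n}$. Since $v$ is holomorphic modulo $\mathcal F^1$, we have $v_{\bar z}\in\mathcal F^1$. By transversality $v_{\bar z}\in\overline{\mathcal F^{n-1}}$, so $v_{\bar z}\in H^{1,n-1}$.

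Thus $\partial_z\langle v,v\rangle=\langle v_z,v\rangle$. Differentiating $\langle v_{\bar z},v\rangle=0$ gives $\langle v_{z\bar z},v\rangle=\|v_{\bar z}\|^2$. Hence
\[
\partial_z\partial_{\bar z}\log\|v\|^2=\frac{\|v_z\|^2\|v\|^2-|\langle v_z,v\rangle|^2}{\|v\|^4}+\frac{\|v_{\bar z}\|^2}{\|v\|^2}.
\]
This is nonnegative. It vanishes exactly when $v_z\in\mathbf Cv$ and $v_{\bar z}=0$, that is, when $v_z+v_{\bar z}\in\mathbf Cv$.
\end{proof}

The next lemma is a variant of a result of Koll\'ar (compare \cite[Theorem 5.20]{Kol87}).

\begin{lemma}\label{mass}
If $\omega_1,\dots,\omega_{m-j}$ are smooth closed real $(1,1)$--forms on $Y$, then
\[
\int_{Y^\circ}\Theta^j\wedge\omega_1\wedge\dots\wedge\omega_{m-j}=P^j\cdot[\omega_1]\cdots[\omega_{m-j}],
\]
and the integral converges absolutely. The same holds for $\Lambda(\HH)$ and $\Lambda(\HH)\otimes P$ with their curvature forms, and on any smooth connected subvariety not contained in $\Delta$.
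\end{lemma}

\begin{proof}
Every $\omega_i$ is a difference of K\"ahler forms. By multilinearity it is enough to show that $\int_{Y^\circ}(\Theta+\omega)^m=(P+[\omega])^m$ for every K\"ahler form $\omega$.

Since $P$ is nef, the class $P+[\omega]$ contains a K\"ahler form $\alpha_0$. Write $\alpha_1=\Theta+\omega=\alpha_0+dd^cu$ and $\ell=\log|s_\Delta|^2$. By Theorem~\ref{known}, 1), $u/\ell$ tends to $0$ near $\Delta$. Given $0<\eta<1$, we have $\alpha_0+\delta\,dd^c\ell\geq(1-\eta)\alpha_0$ on $Y^\circ$ for small $\delta>0$.

Let $u_k$ be a regularized maximum of $u$ and $\delta\ell+k$. The form $\alpha_0+dd^cu_k$ is semipositive. It equals $\alpha_1$ outside a compact subset of $Y^\circ$, and it equals $\alpha_0+\delta\,dd^c\ell$ on any given compact subset when $k$ is large. By Stokes' theorem,
\[
\int_{Y^\circ}\alpha_1^m\geq(1-\eta)^m\int_{Y^\circ}\alpha_0^m .
\]
Since $\alpha_1\geq\omega$, the same argument applies with $\alpha_0$ and $\alpha_1$ interchanged, so the two integrals agree. We used only nefness, semipositivity and the growth of the metric, and these hold in the other cases too.
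\end{proof}

\begin{lemma}\label{criteria}
The bundle $T$ is degenerate in each of the following cases:
\begin{enumerate}
\item[1)] there is an automorphism $\sigma\neq1$ of the Hodge structure at some $w\in\widetilde Y$ such that $\sigma v=v$ on a nonempty open subset of $\widetilde Y$;
\item[2)] there is a unipotent element $e^N\neq1$ of $\Gamma$ such that $\langle Nv,v\rangle=0$ on a nonempty open subset of $\widetilde Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the identity holds on all of $\widetilde Y$, because $\beta$ is real analytic.

In case 1), let $R$ be the largest $\mathfrak g$--stable subspace of $\ker(\sigma-1)\subset H_{\mathbf Q}$. The span of all the vectors $v(y)$ is $\Gamma$--stable, hence $\mathfrak g$--stable, so it lies in $R_{\mathbf C}$. Since $\mathfrak g$ and $\ker(\sigma-1)$ are sub--Hodge structures at $w$, so is $R$. By Theorem~\ref{known}, 3), it is one at every point. The intersection of the $\Gamma$--translates of $R$ defines the required subvariation.

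In case 2), let $\mathfrak n\neq0$ be the $\mathbf Q$--span of the $\Gamma$--conjugates of $N$. It is an ideal of $\mathfrak g$, hence semisimple. It is a sub--Hodge structure at every point, because the circle acts by automorphisms on $\mathfrak g_{\mathbf R}$, which has finitely many ideals. By the equivariance of $\beta$,
\[
\langle\xi v,v\rangle=0\quad\text{for all }\xi\in\mathfrak n_{\mathbf C}.
\]
Fix $y\in\widetilde Y$ and let $\xi\in\mathfrak n^{j,-j}$ with $j>0$. Then $\bar\xi v=0$, because $v\in H^{0,n}$. Therefore
\[
0=\langle[\bar\xi,\xi]v,v\rangle=-\langle\xi v,\xi v\rangle=\pm\|\xi v\|^2 .
\]
So $v$ is killed by the subalgebra $\mathfrak n'$ generated by the $\mathfrak n^{j,-j}$ with $j\neq0$.

This subalgebra is a real, graded ideal of $\mathfrak n_{\mathbf C}$, and its complementary ideal lies in $\mathfrak n^{0,0}$. The real elements of the latter are skew for the Hodge metric, so no nonzero one is nilpotent. The components of a nilpotent element in the ideals of a semisimple Lie algebra are nilpotent. Hence every conjugate of $N$ lies in $\mathfrak n'$, and $\mathfrak n'=\mathfrak n_{\mathbf C}$. The common kernel of $\mathfrak n$ defines the required subvariation.
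\end{proof}

\begin{proof}[Proof of Theorem~\ref{special}]
We extend $\HH$ across the components of $\Delta$ with trivial monodromy and remove them from $\Delta$. A special point is then mapped by $\psi$ into $\Delta\cup Z$. If $Z=Y^\circ$, Baire's theorem would give a single $\sigma$ as in Lemma~\ref{criteria}, 1). Hence $Z\neq Y^\circ$.

We count separately the points mapped into $\Delta$ and into $Z$. For the second count we may replace $Y$ by a log resolution of $\overline Z\cup\Delta$. It is therefore enough to prove the stated bound for the number of points of $\psi^{-1}(D)$, where $D$ is a smooth prime divisor of one of these two kinds:
\begin{enumerate}
\item[(a)] a component of $\Delta$ with nontrivial monodromy;
\item[(b)] a divisor such that $\emptyset\neq D\cap Y^\circ\subset Z$.
\end{enumerate}
Let $L$ be an ample line bundle, let $\omega$ be a K\"ahler form in its class, and let $\nu$ be the maximal rank of $\Theta$. By Lemma~\ref{mass}, $P^\nu L^{m-\nu}>0$. We claim that
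\begin{equation}\label{vanishing}
P^jL^{m-1-j}D=0\quad\text{for }\nu\leq j\leq m-1 .
\end{equation}
For $j>\nu$ this follows from Lemma~\ref{mass}. So assume $j=\nu<m$.

\smallskip

\noindent\emph{Step 1: divisors of kind (a).} The logarithm $N$ of the monodromy around $D$ commutes with all local monodromies at points of $D$. Hence it defines a flat endomorphism of $\HH_{\mathbf Q}$ over $\mathcal U\cap Y^\circ$, for a connected neighborhood $\mathcal U$ of $D$. On $\mathcal U\cap Y^\circ$ consider the real analytic function
\[
\rho=\frac{|\langle Nv,v\rangle|^2}{\langle v,v\rangle^2}.
\]
It has three properties.

First, $\rho>0$ almost everywhere, by Lemma~\ref{criteria}, 2).

Second, $d\rho\wedge\Theta^\nu=0$. Indeed, $\rho$ is locally a function of $\beta$, so $d\rho$ vanishes on $\ker\Theta$ by Lemma~\ref{betti}. At a point where $\Theta^\nu\neq0$ this kernel has real codimension $2\nu$.

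Third, $\rho(y)$ tends to $0$ uniformly as $y$ approaches $D$. To see this, take a polydisc adapted to $\Delta$ in which $D=\{z_1=0\}$, and restrict the period map to the punctured discs on which only $z_1$ varies. By Theorem~\ref{known}, 2), $e^N$ moves the period point of $y$ by a distance $O(1/|\log|z_1||)$. Hence the operator norm $\|e^N\|$ for the Hodge metric at $y$ tends to $1$. In a suitable orthonormal basis $e^N$ is triangular with ones on the diagonal. The squared moduli of its other entries then add up to at most $(\|e^N\|^2-1)\operatorname{rk}H$. Thus $\|N\|$ tends to $0$, and $\rho\leq\|N\|^2$.

Now choose smooth functions $\chi_k:[0,\infty)\to[0,1]$ that vanish near $0$ and converge to $1$ on $(0,\infty)$, and set
\[
\Omega_k=\chi_k(\rho)\,\Theta^\nu\wedge\omega^{m-1-\nu}.
\]
This is a closed positive form on $\mathcal U\cap Y^\circ$. It vanishes near $D$ and has finite mass by Lemma~\ref{mass}. By the Skoda--El Mir theorem \cite[III.2.3]{Dem12}, its extension by zero is a closed current on $\mathcal U$.

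Give $\mathcal O(D)$ a metric such that $|s_D|=1$ outside a compact subset of $\mathcal U$. Its Chern form $\theta_D$ equals $-dd^c\log|s_D|^2$ away from $D$. Near the support of $\Omega_k$, the function $\log|s_D|^2$ agrees with a smooth function with compact support in $\mathcal U$. Hence $\int\Omega_k\wedge\theta_D=0$. By dominated convergence and Lemma~\ref{mass},
\[
P^\nu L^{m-1-\nu}D=\int_{Y^\circ}\Theta^\nu\wedge\omega^{m-1-\nu}\wedge\theta_D=0 .
\]

\smallskip

\noindent\emph{Step 2: divisors of kind (b).} Suppose that \eqref{vanishing} fails. By Lemma~\ref{mass}, $\Theta|_D$ has rank $\nu$ on some ball in $D\cap Y^\circ$, which we lift to $\widetilde Y$. By Baire's theorem we may shrink this ball to a ball $D_0$ on which a single $\sigma\neq1$ preserves the Hodge structure and fixes $v$. Near $w\in D_0$ the map $\beta$ has constant real rank $2\nu$, and so does its restriction to $D_0$. By the constant rank theorem, $\beta$ maps a neighborhood of $w$ in $\widetilde Y$ into $\beta(D_0)$. Then $\sigma v=v$ on this neighborhood, which contradicts Lemma~\ref{criteria}, 1).

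\smallskip

\noindent\emph{Step 3: the estimate.} Fix an integer $k>0$ and set $L_a=aP+L$. We show that $L_a-kD$ is big for large $a$. Choose $c$ such that $cL$ and $cL+D$ are very ample. For $0\leq i<lk$ the divisor $lkcL+iD$ is base--point--free, so
\[
h^0(D,lL_a-iD)\leq h^0(D,l(L_a+kcL)).
\]
Subtracting $D$ one copy at a time, we obtain
\[
h^0(l(L_a-kD))\geq\frac{l^m}{m!}\Bigl(L_a^m-mk\,(L_a+kcL)^{m-1}D\Bigr)+O(l^{m-1}).
\]
We have $L_a^m\geq a^\nu P^\nu L^{m-\nu}$. By \eqref{vanishing}, the subtracted term is a polynomial in $a$ of degree less than $\nu$, and it is zero if $\nu=0$. So $L_a-kD$ is big for large $a$.

Finally choose $c'$, independently of $k$, such that $c'G-L$ is effective. If $\psi(B)$ is not contained in a suitable divisor, then
\[
k\cdot\#\psi^{-1}(D)\leq k\deg\psi^*D\leq a\deg\psi^*P+c'\deg\psi^*G
\]
and $\deg\psi^*G\geq0$. Taking $k\geq c'/\varepsilon$ completes the proof.
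\end{proof}

\section{Uniform positivity of the Hodge bundle}

In this section we prove our main result on variations. We state it for subbundles $T$ of $\LL(\V)$, which are the duals of the quotient bundles of $\E(\V)$. Note that $\deg T\leq0$ by Lemma~\ref{arakelov}.

\begin{theorem}\label{height}
Let $\mathcal S$ be a bounded set of Hodge structures. There is a constant $C$ with the following property. For every curve $B$, every variation $\V$ on $B$ with fibers in $\mathcal S$ and every subbundle $T\subset\LL(\V)$, there is a subvariation $\V'\subset\V$ such that $T\subset\LL(\V')$, $\disc\V'\leq C$ and
\[
s(\V')\leq C(b-\deg T),\qquad \deg\E(\V')\leq C(b-\deg T).
\]
In particular, if $\V_{\mathbf Q}$ is an irreducible variation, every nonzero quotient bundle $U$ of $\E(\V)$ satisfies $\deg U\geq C^{-1}\deg\E(\V)-b$.
\end{theorem}

We first record some properties of bounded sets.

\begin{lemma}\label{bounded}
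Let $\mathcal S$ be a bounded set of Hodge structures.
\begin{enumerate}
\item[1)] The substructures of members of $\mathcal S$ with discriminant at most a given constant form a bounded set.
\item[2)] The intersection and the saturated sum of two substructures $R_1,R_2$ have discriminant at most $\disc R_1\cdot\disc R_2$.
\item[3)] There are an integer $e$ and finitely many variations $\HH_i$ over smooth quasi--projective varieties $M_i$ with the following properties. Their monodromy is trivial modulo $3$ and their period maps have discrete fibers. Every variation on a curve $B$ with fibers in $\mathcal S$ becomes, on a Galois cover $B'\to B$ of degree at most $e$, the pullback of some $\HH_i$ by a rational map $B'\dashrightarrow M_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orthogonal projector onto $R$, multiplied by $\disc R$, is an integral Hodge endomorphism of bounded norm. By Theorem~\ref{known}, 4), the substructures in 1) are parametrized by an algebraic variety, which we stratify into smooth pieces. This proves 1).

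The integer $\disc R$ is the square of the covolume of $R$ for the Hodge metric. So 2) follows from the inequality
\[
\operatorname{covol}(R_1\cap R_2)\operatorname{covol}(R_1+R_2)\leq\operatorname{covol}R_1\operatorname{covol}R_2,
\]
valid in any Euclidean lattice.

For 3), consider a variation over an irreducible variety $M$. By Theorem~\ref{known}, 4), having isomorphic fibers is a closed algebraic equivalence relation on $M$. If its general class has positive dimension, then a general hyperplane section meets the general class, and we replace $M$ by this section and a proper closed subset. Otherwise we separate from $M$ an open subset on which the classes are finite. By induction on the dimension, and after passing to finite \'etale covers, we find finitely many $\HH_i$ with monodromy trivial modulo $3$, in which each member of $\mathcal S$ occurs at least once and a bounded number of times.

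Given $\V$, consider the triples formed by $t\in B$, a point $y$ of some $M_i$ and an isomorphism $\V_t\simeq(\HH_i)_y$. They form an algebraic variety, again by Theorem~\ref{known}, 4). It dominates $B$, and its fibers have bounded cardinality, because the automorphism group of a Hodge structure of rank $r$ is finite and so embeds in $GL_r(\mathbf Z/3)$. We take for $B'$ the Galois closure of a component dominating $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{height}]
By Lemma~\ref{arakelov} the bound on $\deg\E(\V')$ follows from the bound on $s(\V')$. Let $\HH_i$, $M_i$ and $e$ be as in Lemma~\ref{bounded}. Let $c_0$ be as in Lemma~\ref{arakelov}, valid for all ranks and weights in $\mathcal S$, and set $\varepsilon=1/(2c_0e)$.

\smallskip

\noindent\emph{Step 1.} Let $\mathcal P_i\to M_i$ be the bundle of lines in $\LL(\HH_i)$. A rational map from a curve $B'$ to $\mathcal P_i$ gives a variation $\mathbb W$ on $B'$ with unipotent local monodromies and a line subbundle $T'\subset\LL(\mathbb W)$. We claim that there is a constant $C_1$ such that, for every such map, either
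\begin{enumerate}
\item[(a)] $T'\subset\LL(\mathbb W_1)$ for a subvariation $\mathbb W_1\neq\mathbb W$ with $\disc\mathbb W_1\leq C_1$; or
\item[(b)] $(\mathbb W,T')$ has at most $\varepsilon\deg\Lambda(\mathbb W)-C_1\deg T'$ special points.
\end{enumerate}
We prove this for maps into a closed subset $Y_0\subset\mathcal P_i$, by Noetherian induction. We may assume that $Y_0$ is irreducible, and we may disregard the maps into any given proper closed subset of it. If $Y_0$ is a point, then $\mathbb W$ is constant, and either there are no special points or (a) holds with $\mathbb W_1=\ker(\sigma-1)$.

If $\dim Y_0>0$, we compactify a smooth open subset $Y^\circ\subset Y_0$ so that the boundary has simple normal crossings and the tautological line extends to a subbundle. We are then in the situation of Section 2. If this subbundle is degenerate, (a) holds for all curves meeting $Y^\circ$.

Otherwise consider $G=\Lambda\otimes P$. The period map of $\HH_i$ has discrete fibers. So, at a general point of $Y^\circ$, the kernel of the curvature of $\Lambda$ is tangent to the fiber of $\mathcal P_i\to M_i$, on which $\Theta$ is a Fubini--Study form. Hence the curvature of $G$ is semipositive and generically positive. By Lemma~\ref{mass} the nef bundle $G$ is big, and Theorem~\ref{special} gives (b).

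\smallskip

\noindent\emph{Step 2.} We prove the theorem when $T$ is a line bundle, by induction on the largest rank in $\mathcal S$. Set $u=-\deg T$. Let $\pi:B'\to B$ be given by Lemma~\ref{bounded}, let $\mathbb W=\pi^*\V$, and let $T'$ be the saturation of $\pi^*T$ in $\LL(\mathbb W)$.

If (a) holds, the intersection of the Galois conjugates of $\mathbb W_1$ descends to a subvariation $\V_1\neq\V$ with $T\subset\LL(\V_1)$ and $\disc\V_1\leq C_1^e$. By Lemma~\ref{bounded} its fibers lie in a bounded set whose largest rank is smaller, and we conclude by induction.

Suppose that (b) holds. Since $\deg T'\leq0$, both $-\deg T'$ and the length of $T'/\pi^*T$ are at most $eu$. Let $t\in B$ have nontrivial local monodromy and let $x\in B'$ lie over $t$. We show that $x$ is special or lies in the support of $T'/\pi^*T$.

If $x$ is not special, then $\mathbb W$ extends across $x$. A generator of the stabilizer of $x$ acts on the Hodge structure $\mathbb W_x$ as the local monodromy at $t$, hence nontrivially. Since $x$ is not special, it acts nontrivially on $T'_x$. So the invariant sections of $T'$, among them those coming from $T$, vanish at $x$. Using Lemma~\ref{arakelov} we obtain
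\[
s(\V)\leq\varepsilon c_0e\,(b+s(\V))+(C_1+1)eu .
\]
Thus $s(\V)\leq b+2(C_1+1)eu$, and we may take $\V'=\V$.

\smallskip

\noindent\emph{Step 3.} Let $T$ have rank $r$ and degree $-u$. Its Harder--Narasimhan slopes are at most $0$, hence at least $-u$. So $T$ becomes globally generated after twisting by a line bundle of degree $u+2b$. It is therefore generically spanned by $r$ line subbundles of degree at least $-u-2b$. We apply Step 2 to each of them and let $\V'$ be the saturated sum of the resulting subvariations $\V'_j$. Its discriminant is bounded by Lemma~\ref{bounded}, and $s(\V')\leq\sum_js(\V'_j)$.
\end{proof}

\begin{remark}
The term $b$ cannot be omitted. The examples of \cite{CD17} contain irreducible rational variations whose Hodge bundle has positive degree and a nonzero flat quotient.
\end{remark}

\section{The canonical map of a fibered variety}

In this section we prove Theorem~\ref{main.fibered}. Let $f:X\to B$ be a fibration with general fiber $F$ of dimension $n$. Let $\V$ be a variation contained in $R^nf_*\mathbf Z$ modulo torsion and containing the classes of type $(n,0)$. By \cite[Theorem 2.6]{Kol86},
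\[
\E:=\E(\V)=f_*\omega_{X/B},
\]
so the restriction $H^0(K_X)\to H^0(K_F)$ is the evaluation of $\E\otimes\omega_B$ at a general point. We denote by $\E^+$ the part of the Harder--Narasimhan filtration of $\E$ with slopes greater than $2$.

\begin{lemma}\label{slopes}
\begin{enumerate}
\item[1)] The bundle $\E^+\otimes\omega_B$ is globally generated. If $\E^+\neq0$, then $|K_X|$ separates the general fibers of $f$.
\item[2)] If $H^0(K_X)\to H^0(K_F)$ is not surjective, then $b<2p_g(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The slopes of $\E^+\otimes\omega_B$ exceed $2b$. Hence $H^1(\E^+\otimes\omega_B(-D))=0$ for every divisor $D$ of degree at most $2$, which gives 1).

By the same vanishing, all sections of $\mathcal G=(\E/\E^+)\otimes\omega_B$ lift to $\E\otimes\omega_B$. Under the hypothesis of 2), $\mathcal G$ therefore has rank $r\geq1$ and its sections lie in a subbundle of rank $r-1$, whose slopes are at most $2b$. A semistable bundle of slope at most $2b$ has at most $b+1$ sections per unit of rank: twist it by an effective divisor until its slope lies in $(2b-1,2b]$ and apply Riemann--Roch. Since $\E$ is nef, we get
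\[
r(b-1)\leq h^0(\mathcal G)\leq(r-1)(b+1),
\]
so $b\leq2r-1$.
\end{proof}

\begin{theorem}\label{splitting}
Let $\mathcal S$ be a bounded set of Hodge structures. There is a constant $C$ such that, if $\V$ has fibers in $\mathcal S$ and $H^0(K_X)\to H^0(K_F)$ is not surjective, then $\V$ has a subvariation $\V'$, with orthogonal complement $\V''$, for which
\begin{enumerate}
\item[1)] $\E(\V')\neq0$, and the numbers $\disc\V'$, $s(\V')$, $\deg\E(\V')$ and $h^0(\E(\V')\otimes\omega_B)$ are at most $C$;
\item[2)] $\E(\V'')$ is a direct summand of $\E^+$, so $\E(\V'')\otimes\omega_B$ is globally generated.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $T=(\E/\E^+)^*$. Then $T\neq0$, $-\deg T\leq2p_g(F)$ and $b<2p_g(F)$, and $p_g(F)$ is bounded in terms of $\mathcal S$. Let $\V'$ be given by Theorem~\ref{height}. This bounds the first three numbers in 1). The fourth is bounded because $\E(\V')$ is nef, of bounded rank and degree, on a curve of bounded genus. Finally, the summand $\E(\V'')$ of $\E$ annihilates $\LL(\V')\supset T$, so it lies in $\E^+$.
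\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.fibered}]
The variation $\TT$, the bundle $f_*\omega_{X/B}$ and the restriction map do not change under birational modifications over $B$. By the theorem of Hacon--McKernan, Takayama and Tsuji (see \cite{HM06}), $|kK_F|$ is birational for some $k=k(n)$. Its image has degree at most $k^nv$.

After a general projection, $X$ is thus birational over $B$ to a pullback of the universal family of integral hypersurfaces of degree at most $k^nv$ in $\mathbf P^{n+1}$. The base of this family is a finite union of smooth locally closed strata, over each of which the family has a simultaneous projective resolution. The primitive cohomology groups of degree $n$ of the resolved fibers form a bounded set $\mathcal S$ depending only on $n$ and $v$.

Hence we may assume that $\V$ has fibers in $\mathcal S$. We apply Lemma~\ref{slopes} and Theorem~\ref{splitting}, and let $\TT'$ and $\TT''$ be the smallest rational subvariations of $\V'_{\mathbf Q}$ and $\V''_{\mathbf Q}$ containing their classes of type $(n,0)$. If $\TT$ is irreducible, then 2) forces $\TT=\TT'$ and so $p_g(X)\leq C$.
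\end{proof}

\begin{cor}
In the situation of Theorem~\ref{main.fibered}, assume that $\TT$ is irreducible, $p_g(X)>C$ and $\deg f_*\omega_{X/B}>2p_g(F)$. Then the canonical map of $X$ is generically finite if and only if that of $F$ is, and in that case they have the same degree.
\end{cor}

\begin{proof}
The system $|K_X|$ cuts $|K_F|$ on $F$. It separates the general fibers because $\E^+\neq0$.
\end{proof}

\section{Surfaces whose canonical map has high degree}

In this section we prove Theorem~\ref{main.surfaces}. For a fibration $f:S\to B$ in curves of genus $g\geq2$ we take $\V=R^1f_*\mathbf Z$, whose fibers lie in a bounded set depending only on $g$. A subvariation $\V'$ determines an abelian subvariety $A$ of the Jacobian of a general fiber $F$, of degree $\dim A!\,\sqrt{\disc\V'}$. The fiber of $\E(\V'')$ consists of the $1$--forms pulled back from $JF/A$. In this case Theorem~\ref{splitting} can be made more precise.

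\begin{theorem}\label{mechanisms}
For every $g\geq2$ there is a constant $C$ with the following property. Let $f:S\to B$ be a fibration of genus $g$ such that $p_g(S)>C$ and $H^0(K_S)\to H^0(K_F)$ has rank $r<g$. Let $A\subset JF$ be given by Theorem~\ref{splitting}. Then $g-r\leq\dim A<g$, and either
\begin{enumerate}
\item[(i)] $F$ has a nontrivial automorphism acting as the identity on $A$; or
\item[(ii)] $F$ belongs to a non--isotrivial algebraic family of smooth curves whose Jacobians all contain $A$.
\end{enumerate}
Moreover, $r$ is at least the Clifford index of $F$.
\end{theorem}

\begin{proof}
For large $p_g(S)$, the inequalities on $\dim A$ follow from Theorem~\ref{splitting}. Let $M$ be the variety parametrizing curves of genus $g$ with a level $3$ structure and a substructure of $H^1$ whose discriminant is at most the constant of that theorem. It is finite over the moduli space of curves, by Theorem~\ref{known}, 4). The points satisfying (i) form a closed subset $M'\subset M$. The cover $\pi:B'\to B$ that trivializes $\V$ modulo $3$ has degree at most $e=|GL_{2g}(\mathbf Z/3)|$ and comes with a rational map $\psi:B'\dashrightarrow M$.

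Assume that neither (i) nor (ii) holds. We bound $s(\V)$ for all maps $\psi$ into a closed subset $Y_0\subset M$, by Noetherian induction. We may assume that $Y_0$ is irreducible. Since (i) fails, $Y_0\not\subset M'$. Since (ii) fails, the map from $Y_0$ to the moduli space of the polarized abelian varieties $A$ is generically finite onto its image; otherwise every point of $Y_0$ would lie on a curve contracted by this map.

Compactify a smooth open subset $Y^\circ\subset Y_0\setminus M'$ by a simple normal crossings divisor $\Delta$, and let $\HH'$ be the tautological subvariation. By Lemma~\ref{mass}, $\Lambda(\HH')=\det\E(\HH')$ is big, so $a\Lambda(\HH')-\Delta$ is effective for some $a>0$. If $\psi(B')$ is not contained in a suitable proper closed subset, then
\[
\#\psi^{-1}(\Delta)\leq a\deg\E(\pi^*\V')\leq ae\deg\E(\V').
\]

Let $t\in B$ be a point where $\V$ has nontrivial monodromy, and let $x\in B'$ lie over $t$. If $\psi(x)\in Y^\circ$, the pulled back family has a smooth model near $x$. The stabilizer of $x$ acts on this model, so the monodromy at $t$ is induced by a nontrivial automorphism of the fiber over $x$. Since $\psi(x)\notin M'$, this monodromy is nontrivial on $\V'$. Hence
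\[
s(\V)\leq ae\deg\E(\V')+s(\V'),
\]
which is bounded. As $b<2g$, Lemma~\ref{arakelov} bounds $\deg\E$ and therefore $p_g(S)$. This proves the alternative.

In case (i) the Hurwitz formula gives $\dim A\leq(g+1)/2$, so $r\geq(g-1)/2\geq\operatorname{Cliff}(F)$. In case (ii), after a base change, $F$ is a smooth fiber of a non--isotrivial fibration of relative irregularity at least $\dim A$. By \cite[Theorem 1.2]{BGN18}, the relative irregularity of such a fibration is at most $g$ minus the largest Clifford index of a smooth fiber. So again $r\geq g-\dim A\geq\operatorname{Cliff}(F)$.
\end{proof}

Next we produce the fibration from the canonical map. The passage to a ruling of the canonical image follows Xiao \cite{Xia86}.

\begin{theorem}\label{ruled}
For every $k$ there is a constant $C$ with the following property. Let $S$ be a minimal surface of general type with $p_g(S)>C$, whose canonical map $\varphi$ has degree $d\geq3$ onto a surface $W$ covered by a family of irreducible curves of degree at most $k$. Then $S$ has a fibration $f:S\to B$ of genus $g\leq10k+1$, whose general fiber $F$ is mapped onto a curve of the family, and either
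\begin{enumerate}
\item[(a)] $d=4$, $F$ is hyperelliptic and $\deg f_*\omega_{S/B}\leq2g$; or
\item[(b)] $b<2g$, $\varphi|_F$ has degree $d$, and the hypotheses and conclusions of Theorem~\ref{mechanisms} hold.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $p=p_g(S)$. We have $d(p-2)\leq d\deg W\leq K_S^2\leq9(p+1)$. On a resolution of $W$, the index theorem gives $0\leq R^2\leq k^2/(p-2)<1$ for a general curve $R$ of the family. So these curves are the fibers of a fibration onto a curve $B_0$.

Pull this fibration back to a resolution of $\varphi$ and take the Stein factorization, with base $B$ and general fiber $F$. Let $K$ and $M$ be the pullbacks of $K_S$ and of a hyperplane. The classes $K$, $M$ and $F$ are nef. The Cauchy--Schwarz inequality in the negative definite space $M^\perp$ gives $(KF)M^2\leq2(KM)(MF)$. Hence
\[
KF\leq\frac{2\cdot9(p+1)\cdot dk}{d(p-2)}\leq20k .
\]
By the index theorem, the image of $F$ in $S$ has self--intersection at most $400k^2/K_S^2<1$. So the pencil has no base points on $S$, and $2g-2\leq20k$. Write $d=d_1d_2$, where $d_1=\deg\varphi|_F$ and $d_2=\deg(B\to B_0)$.

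Suppose that $H^0(K_S)\to H^0(K_F)$ is not surjective. Then $b<2g$ and Theorem~\ref{mechanisms} applies. As $\E^+\supset\E(\V'')\neq0$, Lemma~\ref{slopes} gives $d_2=1$. This is case (b).

Suppose that it is surjective. Then $d_1\leq2$, so $d_2\geq2$. By Lemma~\ref{slopes}, $\E^+=0$, so $\deg\E\leq2g$. The map from $B$ to a Grassmannian given by the linear span of $\varphi(F)$ factors through $B_0$. Hence the subsheaf of $\E\otimes\omega_B$ generated by global sections is the pullback of a globally generated bundle on $B_0$ of rank $g$. This bundle has at least $p$ sections, so its degree is at least $p-g$. Therefore
\[
d_2(p-g)\leq\deg\E+2g(b-1)\leq2\chi(\E\otimes\omega_B)\leq2p .
\]
For $p>3g$ this forces $d_2=2$, and then $d_1=2$. This is case (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.surfaces}]
Let $W$ be the canonical image and let $p=p_g(S)$ be large. Let $H$ be a general hyperplane section, pulled back to a resolution $\widetilde W$. Then $H^2\leq\frac95(p+1)\leq\frac{19}{10}p$. Since $h^0(\mathcal O_H(H))\geq p-1>\frac12H^2+1$, Clifford's theorem shows that $\mathcal O_H(H)$ is nonspecial. By Riemann--Roch $p-1\leq\frac12(H^2-K_{\widetilde W}H)$, so
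\[
-K_{\widetilde W}H\geq\frac p{10}-2\geq\frac{H^2}{30}.
\]
By the theorem of Miyaoka and Mori \cite[II.5.8]{Kol96}, through each point of $H$ there passes a rational curve of degree at most $4H^2/(-K_{\widetilde W}H)\leq120$. So Theorem~\ref{ruled} applies with $k=120$, and we are in case (b) because $d\geq5$.

Let $V\subset H^0(K_F)$ be the image of $H^0(K_S)$ and let $r=\dim V\geq2$. The curve $\varphi(F)$ spans a $\mathbf P^{r-1}$, so
\begin{equation}\label{degree}
2g-2\geq d(r-1).
\end{equation}
Together with $\dim A\geq g-r$, this gives the bound on $\dim A$. Case (ii) of Theorem~\ref{mechanisms} is case 3).

In case (i), let $\sigma$ be an automorphism of prime order $\ell$ acting as the identity on $A$. Let $V_\sigma$ be the sum of its nontrivial eigenspaces in $H^0(K_F)$. These forms vanish on the tangent space of $A$, so $V_\sigma\subset V$. By the Hurwitz formula and \eqref{degree},
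\[
r\geq\dim V_\sigma\geq\Bigl(1-\frac1\ell\Bigr)(g-1)\geq\frac52\Bigl(1-\frac1\ell\Bigr)(r-1)>r-1 .
\]
Hence $V=V_\sigma$. If $\ell=2$, we are in case 1); then $\varphi|_F$ factors through $F/\sigma$, so $d$ is even.

If $\ell\geq3$, the same inequalities give $r=2$, $g=4$ and $\ell=3$. The Hurwitz estimate is then an equality, so $\sigma$ acts freely. The base divisor of $V$ is $\sigma$--invariant and has degree $6-d\leq1$, so it is zero. This is case 2).
\end{proof}

We end with the canonical covers of scrolls.

\begin{cor}
There is a constant $C$ with the following property. Let $S$ be a minimal surface of general type whose canonical map $\varphi$ has degree at least $3$ onto a rational normal scroll $S(a_1,a_2)$ with $a_1,a_2>C$. Assume that the preimage $F$ of a general line is irreducible. Then $\varphi|_F$ is the Gauss map of a morphism from $F$ to an abelian surface.
\end{cor}

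\begin{proof}
In the proof of Theorem~\ref{ruled} we have $d_2=1$, so we are in case (b) with $B=\mathbf P^1$. The summands of $\E\otimes\omega_B$ of nonnegative degree are $\mathcal O(a_1)$ and $\mathcal O(a_2)$. By Theorem~\ref{splitting}, neither can be a summand of $\E(\V')\otimes\omega_B$, and $\E(\V'')\otimes\omega_B$ is their sum. Thus $JF/A$ is a surface and $\varphi|_F$ is given by its $1$--forms.
\end{proof}

\begin{remark}
Both cases of Theorem~\ref{ruled} appear among the quadruple Galois covers of \cite{GP10}. Types 7 and 8 have a genus $2$ fibration with $\deg f_*\omega_{S/B}$ equal to $4$ and $0$, so they fall under (a), and the bound $2g$ is attained. In Types 3 to 6 the preimage of a line is a curve of genus $3$ with an elliptic quotient of degree $2$, so for large $p_g$ they fall under (b), with an automorphism as in (i).
\end{remark}

\end{document}
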